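# The isomorphism problems for metabelian groups and for commutative rings are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented metabelian group $G$ such that no algorithm decides whether a given finitely presented metabelian group is isomorphic to $G$, or commensurable with $G$. We also prove that isomorphism is undecidable for finitely generated commutative rings, and for irreducible affine varieties over $\mathbb Q$ or $\overline{\mathbb Q}$. These results follow from the undecidability of freeness for projective modules over one finitely generated integral domain.

## 1. Introduction

### Previous results

The isomorphism problem is decidable for finitely generated nilpotent groups (Grunewald–Segal [GS]) and for virtually polycyclic groups (Segal [S1]). Segal recently showed that profinite isomorphism of virtually polycyclic groups is also decidable [S2]. In the other direction, Kirkinskii and Remeslennikov [KR] proved undecidability for solvable groups of derived length 7. Baumslag, Gildenhuys and Strebel [BGS] proved it for finitely presented solvable groups of derived length 3.

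Derived length 2 has remained open; it is Problem (M1) in [BMS]. Finitely generated metabelian groups have decidable word, conjugacy and membership problems, and an extensive algorithmic theory (see [BCR]). Groves and Miller [GM] showed that the free metabelian groups can be recognized among them.

Poonen's survey [P2] lists as open the isomorphism problem for finitely generated commutative rings, and Totaro's question on the isomorphism problem for varieties over $\overline{\mathbb Q}$. The former is decidable for rings whose additive group is finitely generated [GS]. Poonen [P1] proved that the existence of an automorphism of a variety mapping a given point into a given subvariety is undecidable.

### New results

All rings are commutative with 1. Throughout, $k$ is an arbitrary field of characteristic zero, and a subscript $k$ means $\otimes_{\mathbb Z}k$. Two groups are *commensurable* if they have isomorphic subgroups of finite index. Fix any nonempty recursively enumerable set $S\subseteq\mathbb N$.

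**Theorem A.** *There are a finitely presented metabelian group $G$ and a computable sequence of finite presentations of metabelian groups $G_N$, $N\in\mathbb N$, such that:*

1. *if $N\in S$, then $G_N\cong G$;*
2. *if $N\notin S$, then $G_N$ is not commensurable with $G$, and needs more generators than $G$.*

*All these groups are torsion-free, have the same finite quotients, and embed in one general linear group over a rational function field over $\mathbb Q$.*

**Theorem B.** *There are a finitely generated domain $\mathcal A$ and a computable sequence of finite presentations of domains $\mathcal A_N$ such that:*

1. *if $N\in S$, then $\mathcal A_N\cong\mathcal A$;*
2. *if $N\notin S$, then the rings $(\mathcal A_N)_k$ and $\mathcal A_k$ are not isomorphic for any $k$.*

*All the rings $(\mathcal A_N)_k$ and $\mathcal A_k$ are domains.*

**Theorem C.** *There are a finitely generated domain $\Lambda$, an integer $r$, and a computable sequence of idempotent $2r\times2r$ matrices $\Pi_N$ of rank $r$ over $\Lambda$, with images $P_N$, such that:*

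1. *if $N\in S$, then $P_N\cong\Lambda^r$;*
2. *if $N\notin S$, then $(P_N)_k$ is not stably free over $\Lambda_k$ for any $k$.*

Taking $S$ nonrecursive gives the following.

**Corollary.** *No algorithm solves any of these problems:*

- *isomorphism, commensurability, or the minimal number of generators, for finitely presented metabelian groups;*
- *isomorphism of finitely generated commutative rings, even of domains;*
- *isomorphism of geometrically integral affine varieties over $\mathbb Q$ or $\overline{\mathbb Q}$;*
- *freeness of finitely generated projective modules over a suitable fixed finitely generated domain.*

We make no claim about smooth or projective varieties, or about metabelian groups of finite Prüfer rank.

### Method and credit

The arithmeticity test of de Graaf, Detinko and Flannery [GDF] rests on the principle that rational data control integral data up to one common denominator. In their setting, a subgroup of full Hirsch rank has finite index, and the unipotent part does not obstruct integrality.

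Two steps of our proof resemble this principle. The moment vectors of the solutions of a Diophantine equation lie in a group of finite rank. Hence finitely many solutions account for all the others, up to a common denominator (§3). A second common denominator turns a rational identity concerning a nilpotent ideal into an identity over a finitely generated ring (§4). This lets one finitely generated ring encode all of $S$ in its $K_2$.

Several ideas are borrowed:

- Encoding Diophantine equations by the Euler operators $x_i\partial/\partial x_i$ goes back to Adler [A].
- Nonzero nilpotent functions with zero differential are a known phenomenon (cf. Reiffen [R]). The polynomial used in §4 is a standard example.
- The passage from $K_2$ to projective modules in §5 is an explicit form of Milnor's patching constructions [Mi].
- Making both $x$ and $x+1$ invertible to obtain finite presentations is the device of Baumslag [B] and Remeslennikov.

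## 2. Quoted results

We write $\Omega_A$ for the absolute Kähler differentials of a ring $A$. The group $E_r(A)$ is generated by the elementary matrices $e_{ij}(c)$, and $E(A)\subseteq SL(A)$ denote the stable groups.

**(F1)** (Davis–Putnam–Robinson–Matiyasevich [Ma].) There is $p\in\mathbb Z[t_1,\dots,t_n]$ such that $N\in\mathbb N$ lies in $S$ if and only if $p$ has a zero $s\in\mathbb Z^n$ with $s_1=N$.

**(F2)** ([Mi, §§5, 8, 9].) The Steinberg group $\mathrm{St}(A)$ is defined by generators $X_{ij}(c)$ and the Steinberg relations. The group $K_2(A)$ is the kernel of $\mathrm{St}(A)\to E(A)$, $X_{ij}(c)\mapsto e_{ij}(c)$. It is abelian, and $K_2$ commutes with filtered colimits. For units $u,v$, the symbol $\{u,v\}\in K_2(A)$ is functorial and bimultiplicative. It is an explicit word in the $X_{ij}(c)$ with $i,j\le3$ and $c\in\{\pm1,\pm u^{\pm1},\pm v^{\pm1}\}$.

**(F3)** (Homotopy invariance [Q1].) If $O$ is a polynomial ring over a field $k$, then $SL(O)=E(O)$, and $K_2(k)\to K_2(O)$ is an isomorphism.

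**(F4)** (Maazen–Stienstra [MS, §3.12], extending Bloch [Bl]; see also [GT, §1].) Let $I$ be a nilpotent ideal in a $\mathbb Q$-algebra $A$, and suppose that $A\to A/I$ has a ring section. There is an isomorphism
$$\ker\big(K_2(A)\to K_2(A/I)\big)\ \cong\ \ker\big(\Omega_A\to\Omega_{A/I}\big)/dI$$
sending $\{1+b,u\}$ to $\log(1+b)\,du/u$, for $b\in I$ and $u\in A^\times$. Because of the section, the right side embeds in $\Omega_A/dA$. So for $b\in I$ with $b^2=0$,
$$\{1+b,u\}=1\iff b\,du/u\in dA. \tag{1}$$

**(F5)** (Stability [V].) If $A$ is noetherian and $r\ge\dim A+3$, then $GL_r(A)\cap E(A)=E_r(A)$.

**(F6)** (Quillen–Suslin monic inversion [Q2, Theorem 3].) A finitely generated projective $A[T]$-module that becomes free after inverting a monic polynomial is free.

**(F7)** (Bieri–Strebel [BS].) Let $U$ be a finitely generated abelian group and $M$ a finitely generated $\mathbb ZU$-module. For a homomorphism $\chi:U\to\mathbb R$, put $U_\chi=\{u:\chi(u)\ge0\}$. Suppose that for each $\chi\ne0$, the module $M$ is finitely generated over $\mathbb ZU_\chi$ or over $\mathbb ZU_{-\chi}$. Then $M\rtimes U$ is finitely presented.

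Objects below that do not depend on $N$ are chosen once. They amount to a finite quantity of data, which is built into our algorithms.

## 3. Encoding $S$ in a module

Take $p$ from (F1), and let $\mathcal Z\subseteq\mathbb Z^n$ be its zero set. Put $\delta=\max(2,\deg p)$. Multi-indices $\alpha$ lie in $\mathbb N^n$, so $t^\alpha$ involves only $t_1,\dots,t_n$.

The *moment vectors* $\nu(s)=(s^\alpha)_{|\alpha|\le\delta}$, for $s\in\mathcal Z$, generate a free abelian group of finite rank. Choose a finite nonempty set $\mathcal Z_0\subseteq\mathcal Z$ whose moment vectors generate a subgroup of the same rank. This subgroup has finite index $D$. Thus for every $s\in\mathcal Z$ there are integers $c_u$ with
$$D\,\nu(s)=\sum_{u\in\mathcal Z_0}c_u\,\nu(u). \tag{2}$$

Let $L=\mathbb Z^{n+1}$, with basis $\varepsilon_0,\dots,\varepsilon_n$. Write its elements as $a=(a_0,a')$, where $a'=(a_1,\dots,a_n)$. Put
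$$R=\mathbb Z[x_0^{\pm1},\dots,x_n^{\pm1}],\qquad \bar R=R/(x_2-1,\dots,x_n-1)=\mathbb Z[x_0^{\pm1},x_1^{\pm1}].$$
Let $\Sigma=\{0,1\}\times\mathcal Z_0\subseteq L$. In the $R$-module $\big(\bigoplus_{|\alpha|<\delta}R\big)\oplus\bar R$, define
$$m_\sigma=x^\sigma\cdot\big((u^\alpha)_{|\alpha|<\delta},\ \sigma_0\big)\qquad\text{for }\sigma=(\sigma_0,u)\in\Sigma .$$
Let $M$ be the submodule generated by the $m_\sigma$. It contains $\mu=(0,1)$, because $m_{(1,u)}-x_0m_{(0,u)}=x^{(1,u)}\mu$. Put
$$\mu_N=2D\,x_0^2x_1^N\mu\in M .$$
Finally, let $\mathcal R\subseteq M\otimes_{\mathbb Z}L$ be the *additive subgroup* generated by all the elements
$$x^bm_\sigma\otimes b\qquad(b\in L,\ \sigma\in\Sigma).$$

**Lemma 1.** *If $N\in S$, then $\mu_N\otimes\varepsilon_0\in\mathcal R$. If $N\notin S$, then $\mu_N\otimes\varepsilon_0$ does not lie in the subspace $\mathcal R_k\subseteq M_k\otimes L$.*

*Proof.* For $\lambda\in k^\Sigma$ and $q\in k[t_0,\dots,t_n]$, write $\lambda[q]=\sum_\sigma\lambda_\sigma q(\sigma)$. For $a\in L$ put
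$$\rho(a,\lambda)=\sum_\sigma\lambda_\sigma\,x^{a-\sigma}m_\sigma\otimes(a-\sigma).$$
The elements of $\mathcal R_k$ are exactly the finite sums $\sum_a\rho(a,\lambda^a)$. The $\varepsilon_i$-coordinate of $\rho(a,\lambda)$ is
$$x^a\cdot\Big(\big(\lambda[(a_i-t_i)t^\alpha]\big)_{|\alpha|<\delta},\ \lambda[(a_i-t_i)t_0]\Big). \tag{3}$$

Call $(a,\lambda)$ *balanced* if the first component of (3) vanishes for all $i=0,\dots,n$. By induction on $|\alpha|$, this is equivalent to
$$\lambda[t^\alpha]=\lambda[1]\,(a')^\alpha\quad(|\alpha|\le\delta),\qquad \lambda[t_0t^\alpha]=a_0\,\lambda[1]\,(a')^\alpha\quad(|\alpha|<\delta). \tag{4}$$

Suppose $(a,\lambda)$ is balanced. Since $p$ vanishes on $\Sigma$, (4) gives
$$\lambda[1]\,p(a')=\lambda[p]=0. \tag{5}$$
Since $\delta\ge2$, (4) also gives $\lambda[(a_i-t_i)t_0]=0$ for $i\ge1$. Since $t_0^2=t_0$ on $\Sigma$, we have $\lambda[(a_0-t_0)t_0]=a_0(a_0-1)\lambda[1]$. Therefore
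$$\rho(a,\lambda)=\lambda[1]\,a_0(a_0-1)\,x_0^{a_0}x_1^{a_1}\mu\otimes\varepsilon_0. \tag{6}$$

Now let $N\in S$. Choose $s\in\mathcal Z$ with $s_1=N$, and integers $c_u$ as in (2). Set
$$a=(2,s),\qquad \lambda_{(0,u)}=-c_u,\qquad \lambda_{(1,u)}=2c_u.$$
Then $\lambda[t^\alpha]=Ds^\alpha$ and $\lambda[t_0t^\alpha]=2Ds^\alpha$ for $|\alpha|\le\delta$. So $(a,\lambda)$ is balanced, and (6) gives $\mu_N\otimes\varepsilon_0=\rho(a,\lambda)$. This lies in $\mathcal R$ because $\lambda$ is integral.

Conversely, suppose $\mu_N\otimes\varepsilon_0=\sum_a\rho(a,\lambda^a)$ over $k$. The first component of $\mu_N$ is zero, and the $x^a$ are linearly independent in $R_k$. So every $(a,\lambda^a)$ is balanced. Using (6), compare coefficients of $x_0^2x_1^N$ in $\bar R_k$. Some $a$ with $a_1=N$ must have $\lambda^a[1]\ne0$. By (5), $p(a')=0$, so $N\in S$. ∎

## 4. Encoding $S$ in $K_2$

We now construct a ring in which $\mathcal R$ corresponds to exact differential forms.

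### A nilpotent element with zero differential

Let $F=y^2z^2+y^5+z^5$, with partial derivatives $F_y=2yz^2+5y^4$ and $F_z=2y^2z+5z^4$. Put
$$A=\mathbb Z[y,z]\big/\big((F_y,F_z,yF,zF)+(y,z)^6\big).$$
Let $f$ be the image of $F$, and let $\mathfrak n=(y,z)A$. Then
$$A=\mathbb Z\oplus\mathfrak n,\qquad \mathfrak n^6=0,\qquad f\in\mathfrak n,\qquad \mathfrak nf=0,\qquad df=0\text{ in }\Omega_A.$$

Define an additive map $\varphi:\mathbb Z[y,z]\to\mathbb Z$ by
$$\varphi(y^2z^2)=5,\qquad\varphi(y^5)=\varphi(z^5)=-2,$$
and $\varphi=0$ on all other monomials. Among the monomial multiples of the defining relations of $A$, only $yF_y$ and $zF_z$ involve these three monomials. On both, $\varphi$ takes the value $10-10=0$. So $\varphi$ descends to $A$, and $\varphi(f)=1$.

In $A_{\mathbb Q}[t^{\pm1}]$ we have $tf\,dt/t=d(tf)$. By (1), the symbol $\{1+tf,t\}$ is trivial over this ring. As $K_2$ commutes with filtered colimits, there is an integer $D'\ge1$ such that
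$$\{1+tf,\,t\}=1\quad\text{in }K_2\big(A[1/D'][t^{\pm1}]\big). \tag{7}$$

### The ring $B$

For each $\sigma\in\Sigma$, take a copy $\mathfrak n_\sigma$ of $\mathfrak n$, containing the copy $f_\sigma$ of $f$. Form the ring $A'=\mathbb Z\oplus\bigoplus_\sigma\mathfrak n_\sigma$, in which $\mathfrak n_\sigma\mathfrak n_\tau=0$ for $\sigma\ne\tau$. Put
$$C=R\otimes_{\mathbb Z}A',\qquad W=\Big\{\sum_\sigma w_\sigma f_\sigma:\ w_\sigma\in R,\ \sum_\sigma w_\sigma m_\sigma=0\Big\}.$$
Every $\mathfrak n_\tau$ annihilates every $f_\sigma$, so $W$ is an ideal of $C$. Define
$$B=(C/W)[1/D'].$$
This ring is finitely generated, and $B=R[1/D']\oplus I$, where $I$ is the nilpotent ideal generated by the $\mathfrak n_\sigma$.

By the definition of $W$, there is an $R$-linear map $\iota:M\to I$ with $\iota(m_\sigma)=f_\sigma$. The product of any two elements of $\iota(M)$ is zero. Set
$$\xi_N=\{1+\iota(\mu_N),\,x_0\}\in K_2(B).$$

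**Proposition 2.** *If $N\in S$, then $\xi_N=1$. If $N\notin S$, then the image of $\xi_N$ in $K_2(B_k)$ is not in the image of $K_2(k)$.*

*Proof.* By bimultiplicativity, $m\otimes b\mapsto\{1+\iota(m),x^b\}$ defines a homomorphism $M\otimes L\to K_2(B)$. It sends $x^bm_\sigma\otimes b$ to $\{1+x^bf_\sigma,x^b\}$. This symbol is the image of (7) under the ring map that sends $t$ to $x^b$ and $\mathfrak n$ to $\mathfrak n_\sigma$. So the homomorphism kills $\mathcal R$, and Lemma 1 gives the first assertion.

For the second, suppose that the image of $\xi_N$ comes from $K_2(k)$. The $k$-algebra map $B_k\to R_k\to B_k$ fixes the image of $K_2(k)$, and sends $\xi_N$ to $\{1,x_0\}=1$. So $\xi_N=1$ in $K_2(B_k)$. By (1),
$$\iota(\mu_N)\,dx_0/x_0\in dB_k. \tag{8}$$

Define an $R_k$-linear map $\Phi:C_k\to M_k$ by $\Phi(1)=0$ and $\Phi(c)=\varphi(c)m_\sigma$ for $c\in\mathfrak n_\sigma$. Then $\Phi(f_\sigma)=m_\sigma$, so $\Phi(W_k)=0$.

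The $A'_k$-linear derivation $x_i\partial/\partial x_i$ of $C_k$ induces a $C_k$-linear map $\theta_i:\Omega_{C_k}\to C_k$. Define
$$\Psi:\Omega_{C_k}\to M_k\otimes L,\qquad \Psi(\omega)=\sum_{i=0}^n\Phi(\theta_i\omega)\otimes\varepsilon_i .$$
Since $W_k$ is an ideal, $\Psi(W_k\Omega_{C_k})=0$. Also $\Psi(dR_k)=0$, and for $c\in(\mathfrak n_\sigma)_k$ we have
$$\Psi\big(d(x^bc)\big)=\varphi(c)\,x^bm_\sigma\otimes b.$$
Hence $\Psi(dC_k)\subseteq\mathcal R_k$.

We have $B_k=C_k/W_k$. The conormal sequence and the Leibniz rule give
$$\Omega_{B_k}/dB_k=\Omega_{C_k}\big/\big(W_k\Omega_{C_k}+dC_k\big).$$
So $\Psi$ induces a map $\Omega_{B_k}/dB_k\to(M_k\otimes L)/\mathcal R_k$. It sends the form in (8) to the class of $\mu_N\otimes\varepsilon_0$. This class is therefore zero, and Lemma 1 gives $N\in S$. ∎

## 5. Projective modules: proof of Theorem C

### From symbols to invertible matrices

Write $B=O_1/J$, where $O_1$ is a polynomial ring over $\mathbb Z$ in finitely many variables. Let
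$$H=\{(u,v)\in O_1\times O_1:\ u-v\in J\}.$$
This ring is generated by the diagonal copy of $O_1$ and the elements $(0,c)$, where $c$ runs over a finite generating set of $J$. So $H$ is finitely generated.

Take the word in (F2) representing $\xi_N$, and lift its coefficients to $O_1$. This is effective in $N$, since $(1+\iota(\mu_N))^{\pm1}=1\pm x_1^N\iota(\mu_0)$. We obtain a lift $w_N\in\mathrm{St}(O_1)$ of $\xi_N$. Its matrix $g_N\in E_3(O_1)$ is congruent to $1$ modulo $J$. Put
$$\gamma_N=(1,g_N)\in SL_3(H).$$

**Lemma 3.** *If $N\in S$, then $\gamma_N\in E(H)$. If $N\notin S$, then $\gamma_N\notin E(H_k)$.*

*Proof.* The defining presentations show that the kernel of $\mathrm{St}(O_1)\to\mathrm{St}(B)$ is normally generated by the $X_{ij}(c)$ with $c\in J$. If $N\in S$, then $w_N$ lies in this kernel. So $\gamma_N$ is a product of matrices
$$\big(1,\ g\,e_{ij}(c)\,g^{-1}\big)=(g,g)\,e_{ij}\big((0,c)\big)\,(g,g)^{-1},\qquad g\in E(O_1),\ c\in J.$$
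All of these lie in $E(H)$.

Conversely, suppose $\gamma_N\in E(H_k)$, and lift it to $\mathrm{St}(H_k)$. The two projections of the lift are elements $v_1,v_2\in\mathrm{St}((O_1)_k)$ with the same image in $\mathrm{St}(B_k)$. Their matrices are $1$ and $g_N$. Therefore $w_Nv_2^{-1}v_1$ lies in $K_2((O_1)_k)$ and maps to $\xi_N$. By (F3), $\xi_N$ comes from $K_2(k)$. Proposition 2 gives $N\in S$. ∎

### The domain $\Lambda$

Choose a surjection $\pi:O_2\to H$, where $O_2$ is a polynomial ring over $\mathbb Z$ in finitely many variables. Put
$$\Lambda_0=\{q\in O_2[t]:\ \pi(q(0))=\pi(q(1))\}.$$
Then $\Lambda_0=O_2+t\ker\pi+(t^2-t)O_2[t]$. Moreover $O_2[t]$ is spanned by $1$ and $t$ over $O_2[t^2-t]$. So $\Lambda_0$ is generated over $O_2$ by $t^2-t$, $t^3-t^2$, and the elements $tc$, where $c$ runs over a finite generating set of $\ker\pi$.

Choose a finite set $\mathcal B$ of ring generators of $\Lambda_0$, with $0\in\mathcal B$. For a new variable $T$, put
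$$h=\prod_{b\in\mathcal B}(T+b)(T+b+1),\qquad \Lambda=\Lambda_0[T,1/h].$$
Let $U\le\Lambda^\times$ be generated by all $T+b$ and $T+b+1$, for $b\in\mathcal B$. The construction gives the following properties.

- $\Lambda$ is finitely generated, and its fraction field $K$ is a rational function field over $\mathbb Q$.
- $\Lambda_k$ is a domain, since it embeds in $(O_2)_k[t,T,1/h]$.
- $U$ is free abelian of finite positive rank, and contains $T$ and $T+1$.
- The natural map $\mathbb ZU\to\Lambda$ is surjective.

Fix an integer $r\ge\max(\dim H+3,\ \operatorname{rank}U)$, and regard $\gamma=\gamma_N$ as an element of $SL_r(H)$.

### The idempotents

Whitehead's identity writes $\operatorname{diag}(\gamma,\gamma^{-1})$ explicitly as a product of elementary matrices $e_{ij}(c)$ of size $2r$. Replace each factor by $e_{ij}(t\tilde c)$, where $\tilde c\in O_2$ and $\pi(\tilde c)=c$. This gives $Y\in E_{2r}(O_2[t])$ with
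$$Y(0)=1,\qquad \pi Y(1)=\operatorname{diag}(\gamma,\gamma^{-1}).$$
The lifts $\tilde c$ can be found by enumeration, since equality in $H\subseteq O_1\times O_1$ is decidable.

Let $\Pi=\operatorname{diag}(1_r,0_r)$ and $\Pi_N=Y\Pi Y^{-1}$. Then $\pi\Pi_N(0)=\Pi=\pi\Pi_N(1)$. So $\Pi_N$ is an idempotent of rank $r$ over $\Lambda_0$, computable from $N$. Put
$$P_N^0=\Pi_N\Lambda_0^{2r},\qquad P_N=\Pi_N\Lambda^{2r}.$$

*Proof of Theorem C(1).* Let $N\in S$. By Lemma 3 and (F5), $\gamma\in E_r(H)$. As above, there is $V\in E_r(O_2[t])$ with $V(0)=1$ and $\pi V(1)=\gamma$. Put $Y'=Y\operatorname{diag}(V^{-1},V)$. Then $\pi Y'(0)=\pi Y'(1)=1$, so $Y'\in GL_{2r}(\Lambda_0)$. Since $\Pi_N=Y'\Pi Y'^{-1}$, the module $P_N$ is free of rank $r$. ∎

*Proof of Theorem C(2).* Suppose $(P_N)_k\oplus\Lambda_k^j$ is free. Let $P'=(P_N^0)_k\oplus(\Lambda_0)_k^j$. Then $P'[T]$ becomes free after inverting the monic polynomial $h$. By (F6), $P'[T]$ is free. Setting $T=0$ shows that $P'$ is free of rank $r+j$.

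Hence there are matrices $\Theta,\Theta'$ over $(\Lambda_0)_k$ with
$$\Theta\Theta'=\Pi_N\oplus1_j,\qquad\Theta'\Theta=1_{r+j}.$$
Let $Y_1$ consist of the first $r$ columns of $Y$, and $Y_2$ of the first $r$ rows of $Y^{-1}$. Then $Y_1Y_2=\Pi_N$ and $Y_2Y_1=1_r$. So the square matrix
$$Z=(Y_2\oplus1_j)\,\Theta$$
is invertible over $(O_2)_k[t]$, with inverse $\Theta'(Y_1\oplus1_j)$.

We have $\pi\Theta(1)=\pi\Theta(0)$ and $\pi Y_2(1)=\gamma^{-1}\pi Y_2(0)$. Therefore
$$\gamma\oplus1_j=\pi\big(Z(0)Z(1)^{-1}\big).$$
The determinant of $Z$ is a unit of a polynomial ring over $k$, so it is constant. Thus $Z(0)Z(1)^{-1}$ has determinant 1, and lies in $E((O_2)_k)$ by (F3). Hence $\gamma\in E(H_k)$, and Lemma 3 gives $N\in S$. ∎

## 6. Metabelian groups: proof of Theorem A

Let $U$ act on $\Lambda$-modules by multiplication, and define
$$G=\Lambda^r\rtimes U,\qquad G_N=P_N\rtimes U.$$
These groups are torsion-free and metabelian. Since $P_N\otimes_\Lambda K\cong K^r$, they embed in $K^r\rtimes K^\times\le GL_{r+1}(K)$. If $N\in S$, then $G_N\cong G$ by Theorem C.

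### Finite presentations

Let $\chi:U\to\mathbb R$ be a nonzero homomorphism. For some $b\in\mathcal B$, the values of $\chi$ on the three units $1$, $T+b$, $T+b+1$ are not all equal. After replacing $\chi$ by $-\chi$ if necessary, their minimum is attained exactly once.

Each of these three units is a signed sum of the other two. Dividing by the one with the least value gives
$$1=\pm u_1\pm u_2\quad\text{in }\Lambda,\qquad\text{with }u_1,u_2\in U,\ \chi(u_1)>0,\ \chi(u_2)>0.$$
For any $u\in U$ and large $j$, the element $u=u(\pm u_1\pm u_2)^j$ lies in the image of $\mathbb ZU_\chi$. So $\mathbb ZU_\chi\to\Lambda$ is surjective.

By (F7), both $G$ and $\Gamma=\Lambda^{2r}\rtimes U$ are finitely presented. Fix a finite presentation of $\Gamma$. The group $G_N$ is isomorphic to the quotient of $\Gamma$ by the normal closure of the $2r$ columns of $1-\Pi_N$. Words for these columns can be found by enumeration, since equality in $K$ is decidable. This computes a finite presentation of $G_N$.

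### Finite quotients

Let $P$ be $P_N$ or $\Lambda^r$. A normal subgroup of finite index in $P\rtimes U$ meets $P$ in a $\Lambda$-submodule of finite index. This submodule contains $\mathfrak aP$ for some ideal $\mathfrak a$ of finite index in $\Lambda$.

The module $P/\mathfrak aP$ is projective of constant rank $r$ over the finite ring $\Lambda/\mathfrak a$, so it is free. Thus the finite quotients of $P\rtimes U$ are exactly the finite quotients of the groups $(\Lambda/\mathfrak a)^r\rtimes U$. These do not depend on $P$.

### The number of generators

Let $v_1,\dots,v_r$ be a basis of $\Lambda^r$, and let $u_1,\dots,u_r$ generate $U$. Consider the elements $(0,T+1)$ and $(v_i,u_i)$ of $G$. The commutator of the first with $(v_i,u_i)$ is $(Tv_i,1)$. As $T$ is a unit, the $U$-conjugates of these commutators generate $\Lambda^r$. So $G$ is generated by $r+1$ elements.

Now suppose that $G_N$ is generated by $r+1$ elements $(v_i,u_i)$, $0\le i\le r$. The ideal generated by the $u_i-1$ contains $u-1$ for every $u\in U$. In particular, it contains the unit $T$. Hence
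$$P''=\Big\{c\in\Lambda^{r+1}:\ \sum_ic_i(u_i-1)=0\Big\}$$
is stably free of rank $r$.

The pairs $(\sum c_iv_i,\ u)$ with $c\in\Lambda^{r+1}$, $u\in U$ and $\sum c_i(u_i-1)=u-1$ form a subgroup of $G_N$. It contains the generators, so it is all of $G_N$. Taking $u=1$ shows that $c\mapsto\sum c_iv_i$ maps $P''$ onto $P_N$. Both modules are torsion-free of rank $r$, so this map is an isomorphism. Thus $P_N$ is stably free, and $N\in S$ by Theorem C.

In particular, **$G_N\cong G$ if and only if $N\in S$.**

### Commensurability

We first show that every subgroup $U'$ of finite index in $U$ generates the field $K$. Let $j=|U:U'|$, and let $x=T+b$ with $b\in\mathcal B$. The polynomials
$$X^j-x^j\qquad\text{and}\qquad(X+1)^j-(x+1)^j$$
have coefficients in $\mathbb Q(U')$. A common root has the form $\zeta x$, where $\zeta^j=1$ and $(\zeta x+1)^j=(x+1)^j$. Since $x$ is transcendental over $\mathbb Q$, comparing linear terms gives $\zeta=1$. So their greatest common divisor is $X-x$, and $x\in\mathbb Q(U')$. These elements $x$ generate $K$.

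Next, let $P$ be $P_N$ or $\Lambda^r$, and let $\Delta$ have finite index in $P\rtimes U$. Then $[\Delta,\Delta]$ is a nonzero subgroup of $P$, and no $u\ne1$ fixes a nonzero element of $P$. So $\Delta\cap P$ is the centralizer of $[\Delta,\Delta]$ in $\Delta$. Also $(\Delta\cap P)\otimes\mathbb Q=P_{\mathbb Q}$.

Suppose that $G$ and $G_N$ are commensurable. By the preceding paragraph, there are an isomorphism $\theta:U'\to U''$ between finite index subgroups of $U$, and a $\mathbb Q$-linear bijection
$$\beta:\Lambda_{\mathbb Q}^r\to(P_N)_{\mathbb Q},\qquad\beta(uv)=\theta(u)\beta(v)\quad(u\in U').$$
Both modules are faithful over $\Lambda_{\mathbb Q}$. So conjugation by $\beta$ extends $\theta$ to an isomorphism between the $\mathbb Q$-subalgebras of $K$ generated by $U'$ and $U''$. Both subalgebras have fraction field $K$. Hence $\theta$ extends to an automorphism of $K$, and $\beta$ extends to a $\theta$-semilinear bijection $K^r\to P_N\otimes_\Lambda K$.

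For both choices of $P$ we have
$$\{c\in K:\ cP_{\mathbb Q}\subseteq P_{\mathbb Q}\}=\Lambda_{\mathbb Q}.$$
This is clear for $\Lambda^r$. For $P_N$, the inclusion forces $c\Pi_N$ to have entries in $\Lambda_{\mathbb Q}$, and the trace of this matrix is $cr$.

It follows that $\theta(\Lambda_{\mathbb Q})=\Lambda_{\mathbb Q}$. So $\beta$ carries a $\Lambda_{\mathbb Q}$-basis of $\Lambda_{\mathbb Q}^r$ to a $\Lambda_{\mathbb Q}$-basis of $(P_N)_{\mathbb Q}$. Theorem C with $k=\mathbb Q$ gives $N\in S$. This completes the proof of Theorem A. ∎

## 7. Rings and varieties: proof of Theorem B

Put
$$\mathcal A=\Lambda[X_1,\dots,X_r],\qquad\mathcal A_N=\operatorname{Sym}_\Lambda(P_N).$$
The ring $\mathcal A_N$ is the quotient of $\Lambda[X_1,\dots,X_{2r}]$ by the linear forms given by the columns of $1-\Pi_N$. So a finite presentation of $\mathcal A_N$ is computable from a fixed presentation of $\Lambda$.

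Symmetric powers of a projective module are projective, hence torsion-free. So $\mathcal A_N$ and $(\mathcal A_N)_k$ embed in polynomial rings over fields, and are domains. If $N\in S$, then $\mathcal A_N\cong\mathcal A$ by Theorem C.

Conversely, let $\psi:(\mathcal A_N)_k\to\mathcal A_k$ be a ring isomorphism. Both rings are $\mathbb N$-graded domains with degree zero part $\Lambda_k$, so their units lie in $\Lambda_k$. Moreover $\Lambda_k$ is generated as a ring by $k^\times$ and $U$. Thus in both rings $\Lambda_k$ is the subring generated by the units, and $\psi$ restricts to an automorphism of $\Lambda_k$.

Compose $\psi$ with the inverse of this automorphism, acting on the coefficients of $\Lambda_k[X_1,\dots,X_r]$. We may then assume that $\psi$ is $\Lambda_k$-linear.

Let $\mathfrak p$ be the ideal of $(\mathcal A_N)_k$ generated by the elements of positive degree. Then $\psi(\mathfrak p)$ is the kernel of a $\Lambda_k$-algebra map $\mathcal A_k\to\Lambda_k$. So $\psi(\mathfrak p)=(X_1-c_1,\dots,X_r-c_r)$ for some $c_i\in\Lambda_k$. Hence
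$$(P_N)_k\cong\mathfrak p/\mathfrak p^2\cong\psi(\mathfrak p)/\psi(\mathfrak p)^2\cong\Lambda_k^r .$$
By Theorem C, $N\in S$. ∎
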